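\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\KL}{\operatorname{KL}}
\DeclareMathOperator*{\avg}{avg}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Fourier dimension of self-affine measures]{Fourier dimension of typical homogeneous self-affine measures}
\author{Claude}
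\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be the self-affine measure on $\R^d$, $d\ge1$, given by maps $f_j(x)=Ax+b_j$ and weights $p_j$, $j\in\cA$. For every choice of translations and weights, we compute the exact power rate of decay of $\widehat\mu$ for almost every matrix $A$ with real eigenvalues and spectral radius below an explicit threshold. One of the two inequalities holds for all spectral radii. As an application we obtain the Fourier dimension of almost every Cantor--Lebesgue measure, and of almost every Bernoulli convolution with parameter less than $0.64$, together with the weighted $L^q$ integrability exponents of their Fourier transforms. In this range this is the sharp form of the theorem of Erd\H{o}s and Kahane. The proof rests on a sharp large deviation bound for geometric progressions modulo one, which we establish by an entropy argument on an infinite-dimensional torus.
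\end{abstract}

\maketitle

\section{Introduction and the main results}

\subsection{Decay exponent of self-affine measures}

Let $f_j(x)=A_jx+b_j$, $j\in\cA$, be finitely many invertible affine contractions of $\R^d$, and let $p_j>0$ be weights adding up to $1$. The associated \textit{self-affine measure} is the unique probability measure with $\mu=\sum_jp_jf_j\mu$. We study how fast its Fourier transform $\widehat\mu(\xi)=\int e^{-2\pi i\xi\cdot x}\,d\mu(x)$ tends to zero. This is measured by the \textit{decay exponent}
$$\alpha(\mu)=\liminf_{|\xi|\to\infty}\frac{-\log|\widehat\mu(\xi)|}{\log|\xi|},$$
or by the \textit{Fourier dimension} $\dim_F\mu=\min\{d,2\alpha(\mu)\}$.

Much is known about when $\alpha(\mu)$ is positive. Erd\H{o}s \cite{Er40} proved positivity for almost every Bernoulli convolution, and Kahane \cite{Ka} showed that the exceptional parameters have dimension zero, see also \cite{PSS}. Solomyak extended this to typical self-similar measures on the line \cite{So21} and to typical homogeneous self-affine measures with diagonal linear part \cite{So22}. Li and Sahlsten \cite{LS} proved positivity for a large class of irreducible linear parts. Some restriction is needed, since Pisot numbers can destroy the decay \cite{Er39} and the decay can be very slow \cite{BB}. We refer to \cite{BKS,FY} and the survey \cite{Sah} for further results.

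These results give lower bounds for $\alpha(\mu)$, sometimes explicit ones, but not its value. As far as we know, a positive value of $\alpha(\mu)$ has not been determined for any self-affine measure on a Cantor set, nor for almost every member of a family of them. We determine it for typical \textit{homogeneous} systems, that is, when $A_j=A$ for all $j$.

Fix distinct vectors $b_j\in\R^d$ and weights $p_j$, where $|\cA|\ge2$, and write $\mu_A$ for the resulting measure. The differences of the $b_j$ generate a free abelian group. Choose a basis $\beta_1,\dots,\beta_r$ of it and a letter $j_0$, and let $m_j\in\Z^r$ be the coordinate vector of $b_j-b_{j_0}$. On $\T^r=\R^r/\Z^r$ put
$$\phi(x)=\sum_{j\in\cA}p_je^{-2\pi i\,m_j\cdot x},\qquad P(q)=-\log\int_{\T^r}|\phi(x)|^q\,dx\quad(q>0),$$
and define
\begin{equation}\label{eq:Lambda}
\Lambda(L)=\max_{q>0}\frac{P(q)-L}{q},\qquad L>0.
\end{equation}
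The maximum is attained at a single point $q(L)$. Let $\varrho_0$ be the supremum of those $\varrho\in(0,1)$ for which $P(q(L))\le2L$ whenever $L\ge\log\varrho^{-1}$. We will see in Lemma \ref{lma:P} that $\varrho_0>0$.

\begin{theorem}\label{thm:main}
For Lebesgue almost every $A\in\mathrm{GL}(d,\R)$ whose eigenvalues are real and of modulus less than $\varrho_0$, we have
\begin{equation}\label{eq:main}
\alpha(\mu_A)=\frac{\Lambda(\log|\det A|^{-1})}{\log\lambda_{\min}^{-1}},
\end{equation}
where $\lambda_{\min}$ is the least modulus of an eigenvalue of $A$. The inequality $\le$ in \eqref{eq:main} holds for almost every $A$ whose eigenvalues are real and of modulus less than $1$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(1)] No separation condition is assumed, and the translations and weights are arbitrary.
\item[(2)] The proof applies to almost every \textit{diagonal} matrix, provided that for each $l$ the $l$-th coordinates of $\beta_1,\dots,\beta_r$ are rationally independent. For two maps this says that $b_1-b_2$ has no zero coordinate.
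\item[(3)] We expect \eqref{eq:main} to hold with $\varrho_0$ replaced by $1$, but we do not prove this. Non-real eigenvalues, and the non-commuting linear parts of \cite{LS}, are not treated here.
\end{itemize}
\end{remark}

\subsection{Cantor--Lebesgue measures and Bernoulli convolutions}

Let $\nu_\lambda$ be the law of $\sum_{n\ge0}\pm\lambda^n$ with fair independent signs. It is the Cantor--Lebesgue measure when $\lambda<1/2$, and a Bernoulli convolution with overlaps when $\lambda>1/2$. Here $|\phi(x)|=|\cos\pi x|$ and $\varrho_0>0.64$.

\begin{cor}\label{cor:bernoulli}
For almost every $\lambda\in(0,0.64)$,
$$\alpha(\nu_\lambda)=\max_{q>0}\ \frac{1}{q\log\lambda^{-1}}\,\log\frac{\lambda\sqrt\pi\,\Gamma(\frac q2+1)}{\Gamma(\frac{q+1}2)}.$$
\end{cor}

For typical $\lambda$ near $1/3$ this gives $\dim_F\nu_\lambda\approx0.060$, and for typical $\lambda$ near $1/2$ it gives $\dim_F\nu_\lambda\approx0.226$. By Stirling's formula, the typical Fourier dimension is asymptotic to $\pi\lambda^2/(2e\log\lambda^{-1})$ as $\lambda\to0$.

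We can also compute the decay of $\widehat\mu$ on average. For a measure on $\R$ put
$$s_q(\mu)=\sup\Big\{s\in\R:\int_{|\xi|\ge1}|\widehat\mu(\xi)|^q|\xi|^{s-1}\,d\xi<\infty\Big\}.$$
Thus $s_2(\mu)$ is the Sobolev dimension of $\mu$.

\begin{theorem}\label{thm:Lq}
Let $d=1$. For almost every $\lambda\in(0,1)$, with $L=\log\lambda^{-1}$ and $\mu=\mu_\lambda$, the following hold for all $q>0$.
\begin{itemize}
\item[(i)] $s_q(\mu)\ge\min\{P(q)/L,2\}$ and $\alpha(\mu)\ge(\min\{P(q)/L,2\}-1)/q$.
\item[(ii)] $s_q(\mu)\le P(q)/L$ if $q\le q(L)$, and $s_q(\mu)\le1+q\Lambda(L)/L$ if $q\ge q(L)$.
\end{itemize}
If moreover $\lambda<\varrho_0$, then equality holds in \textup{(ii)}.
\end{theorem}

For example, $\nu_\lambda$ has Sobolev dimension $\log2/\log\lambda^{-1}$ for almost every $\lambda<1/\sqrt2$. This goes beyond the transversality interval used by Peres and Schlag \cite{PS}. For typical $\lambda\to1$, the exponent $\alpha(\nu_\lambda)$ is determined within a factor of two: it lies between $(\frac12-o(1))\log2/L$ and $\log2/L$.

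\subsection{Geometric progressions modulo one}

When $d=r=1$ and $\theta=1/\lambda$, the quantity $|\widehat\mu(\xi)|$ is a product of values of $|\phi|$ along a geometric progression $t,t\theta,\dots,t\theta^{n-1}$ modulo one. There are about $e^{Ln}$ distinguishable progressions of this length. If they behaved like independent uniform points of $\T^n$, then the largest product would be about $e^{-\Lambda(L)n}$. This is Shannon's rate--distortion bound for a random code \cite{Sha}. We show that for typical $\theta$ the geometric progressions do neither better nor worse. The Erd\H{o}s--Kahane method only sees progressions that stay very close to the integers, which is why it does not give the exponent.

The main step is Proposition \ref{prop:key}, which bounds the size of every slice of a product set in $(\T^r)^{\Z}$ by a line of geometric progressions. It is an infinite-dimensional relative of the theorems of Shmerkin \cite{Shm} and Wu \cite{Wu} on Furstenberg's intersection conjecture. Its proof does not use their results, but it borrows a principle from Hochman \cite{Ho}, applied to ergodic measures in \cite{JR}: under exponential separation, a loss of entropy forces saturation. The recurrence argument in Lemma \ref{lma:span} is standard in measure rigidity, see \cite{KS}. Large deviations for lacunary sums, and their dependence on arithmetic, were studied in \cite{AGKPR}.

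\section{Preliminaries on self-affine geometry}

\subsection{Product formula and the function $P$}

We write $|E|$ for the Lebesgue measure of a set $E$, and $\avg_E$ for the mean value over it. Almost every matrix with real eigenvalues is $M\operatorname{diag}(\lambda_1,\dots,\lambda_d)M^{-1}$ with distinct $|\lambda_l|$. Replacing $\mu$ by $M^{-1}\mu$ changes neither $\alpha$ nor $P$. For almost every $M$ and each $l$, the $l$-th coordinates of $M^{-1}\beta_1,\dots,M^{-1}\beta_r$ are rationally independent. By Fubini's theorem we may therefore assume that
$$B:=A^{-1}=\operatorname{diag}(\theta_1,\dots,\theta_d),\qquad|\theta_l|>1,$$
and that the map $\tau(\xi)=(\beta_1\cdot\xi,\dots,\beta_r\cdot\xi)$ sends each standard basis vector $e_l$ to a vector with rationally independent coordinates. Our statements then concern almost every $\theta=(\theta_1,\dots,\theta_d)$. Self-affinity gives
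\begin{equation}\label{eq:product}
|\widehat\mu(B^{N-1}v)|=|\widehat\mu(Av)|\prod_{j=0}^{N-1}|\phi(\tau B^jv)|.
\end{equation}

Put $K(q)=P(q)-qP'(q)$. Under the probability density $e^{P(q)}|\phi|^q$, the mean of $\log|\phi|$ is $-P'(q)$, and the mean of the logarithm of the density is $K(q)$.

\begin{lemma}\label{lma:P}
The function $K$ is an increasing bijection of $(0,\infty)$. We have $q(L)=K^{-1}(L)$ and $\Lambda(L)=P'(q(L))$, and $\Lambda$ is decreasing. Moreover $\varrho_0>0$, and $\varrho_0>0.64$ for two maps with equal weights.
\end{lemma}

\begin{proof}
The function $P$ is smooth, increasing and strictly concave, with $P(0^+)=0$. So $K'=-qP''>0$ and $K(0^+)=0$. Since the $m_j$ generate $\Z^r$, the function $|\phi|$ equals $1$ only at $0$, and this maximum is non-degenerate. Hence $P(q)=\frac r2\log q+O(1)$ for $q\ge1$, and by concavity $qP'(q)\le2(P(q)-P(q/2))=O(1)$. Thus $K(q)\to\infty$, and $P(q)\le2K(q)$ for large $q$. The claims about $q(L)$ and $\Lambda$ follow by differentiating in \eqref{eq:Lambda}, and we get $\varrho_0>0$.

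For two equal weights, $e^{-P(q)}=\Gamma(\frac{q+1}2)/(\sqrt\pi\,\Gamma(\frac q2+1))$, so $qP'(q)=\int_0^1\frac t{1+t}\,d(t^q)$. This increases with $q$ and is less than $1/2$. At $q=4$ it equals $4\log2-7/3<0.44$, while $K(4)>0.54$. Therefore $qP'(q)\le K(q)$, that is $P(q)\le2K(q)$, whenever $K(q)\ge0.44$. Finally $e^{-0.44}>0.64$.
\end{proof}

\subsection{Regularity of exponential sums}

\begin{lemma}\label{lma:remez}
Let $\psi(w)=\sum_{j\in\cA}c_je^{2\pi i\omega_j\cdot w}$ be non-zero, where $\omega_j\in\R^d$.
\begin{itemize}
\item[(i)] For every convex body $Q$ and $t>0$,
$$|\{w\in Q:|\psi(w)|<t\sup\nolimits_Q|\psi|\}|\le Ct^{1/|\cA|}|Q|,$$
where $C$ depends only on $d$ and $|\cA|$.
\item[(ii)] If $Q$ is a fixed cube centred at $0$ and the $\omega_j$ lie in a fixed bounded set, then $\sup_{3Q}|\nabla\psi|\le C\sup_Q|\psi|$.
\end{itemize}
\end{lemma}

\begin{proof}
For $d=1$, part (i) follows from the Tur\'an--Nazarov inequality \cite{Na}. This states that $\sup_I|\psi|\le(C|I|/|E|)^{|\cA|-1}\sup_E|\psi|$ for every interval $I$ and measurable $E\subset I$. For general $d$, let $E\subset Q$ be the sublevel set. By polar coordinates, some chord of $Q$ starting at a maximum point of $|\psi|$ meets $E$ in proportion at least $|E|/(d|Q|)$. Apply the inequality on this chord.

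On every line, $\psi$ solves a monic linear differential equation of order $|\cA|$ with bounded constant coefficients. By compactness, $\sup|\psi'|\le C\sup|\psi|$ on unit segments. By (i), the supremum of $|\psi|$ over a fixed larger cube is at most $C\sup_Q|\psi|$. This gives (ii).
\end{proof}

In particular $|\phi|^{-t}$ is integrable for small $t>0$.

\subsection{Exponential separation}

\begin{definition}
A pair $(\vartheta,\gamma)\in\R\times\R^r$ is \textit{separated} if for every $H$ there is $C$ such that
$$\Big|\sum_{j=0}^{n-1}(k_j\cdot\gamma)\vartheta^j\Big|\ge e^{-Cn}$$
for all $n\ge1$ and all $k_0,\dots,k_{n-1}\in\Z^r\cap[-H,H]^r$ that are not all zero. We call $\theta$ \textit{generic} if the $|\theta_l|$ are distinct and every pair $(\theta_l,\tau e_l)$ is separated.
\end{definition}

\begin{lemma}\label{lma:generic}
Almost every $\theta$ is generic.
\end{lemma}

\begin{proof}
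Fix $l$, $H$ and $0<\varrho<1$, and take $\gamma=\tau e_l$. After division by its top power of $\vartheta$, the sum above becomes a polynomial $u(1/\vartheta)$ with bounded coefficients and with $|u(0)|\ge c>0$. These polynomials form a normal family in the unit disc, and $0$ is not a limit of it. So they have boundedly many zeros in a neighbourhood of $[-\varrho,\varrho]$, and after these zeros are divided out they are uniformly bounded below on $[-\varrho,\varrho]$. Hence $|\{z\in[-\varrho,\varrho]:|u(z)|<t\}|\le Ct^{c'}$ for some $c'>0$. There are at most $(2H+1)^{rn}$ sums of length $n$, and all the sums together have countably many zeros. The Borel--Cantelli lemma completes the proof.
\end{proof}

\section{Large deviation theorem for linear orbits on the torus}\label{sec:key}

\begin{definition}[Admissible pairs]
Let $V$ be a Euclidean space, and let $J:V\to V$ and $\tau:V\to\R^r$ be linear. The pair $(J,\tau)$ is \textit{admissible} if
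\begin{itemize}
\item[(1)] the eigenvalues of $J$ are real and of modulus greater than $1$, and distinct eigenvalues have distinct moduli;
\item[(2)] $(\vartheta,\tau v)$ is separated whenever $Jv=\vartheta v$ and $v\ne0$.
\end{itemize}
\end{definition}

Jordan blocks are allowed. They will arise when we vary the parameter $\theta$.

\begin{prop}\label{prop:key}
Let $(J,\tau)$ be admissible, let $Q\subset V$ be a ball, and let $g:\T^r\to[0,\infty)$ be continuous. Then
$$\limsup_{N\to\infty}\ \sup_{y\in(\T^r)^N}\Big(\int_Q\prod_{j=0}^{N-1}g(y_j+\tau J^jv)\,dv\Big)^{1/N}\le\max\Big\{\int g,\ \frac{\max g}{|\det J|}\Big\}.$$
\end{prop}

The first term on the right is obtained by averaging over $y$. The second is obtained by placing every $y_j$ at a maximum point of $g$. So the proposition says that one of these two trivial choices is optimal. It is proved in Section \ref{sec:proofkey}.

\begin{remark}\label{rem:blocks}
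If $(J,\tau)$ is admissible, then so is $(J^n,(\tau J^j)_{0\le j<n})$. Hence the proposition also applies to a function $g$ on $(\T^r)^n$, evaluated on consecutive blocks of length $n$, with $|\det J|^n$ in place of $|\det J|$.
\end{remark}

\section{Proof of the main results}

\subsection{Strategy of the proof}

To bound $\widehat\mu$ from above, we integrate a power of the product \eqref{eq:product} over both the frequency and the parameter. Locally, this pair moves along the orbits of a Jordan matrix of determinant $|\det B|^2$, to which Proposition \ref{prop:key} applies. This is the source of the factor $2$ in the definition of $\varrho_0$.

To find frequencies at which $\widehat\mu$ is large, we choose their digits block by block. Proposition \ref{prop:key} first shows that a good choice exists for most positions of a block. It then shows that our construction seldom meets the other positions.

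\subsection{Reduction to linear orbits}

A \textit{pattern} of length $N$ is a vector $s\in\{0,\dots,N\}^d$ with $\min_ls_l=0$. For $\eta\in\R^d$ and an integer $j$ put
$$z(j)=(\eta_l\theta_l^{\,j-s_l})_{1\le l\le d},\qquad x_j=\tau z(j),\qquad I(j)=\{l:s_l\le j\}.$$
Fix a generic $\theta^0$. Let $E=\prod_lE_l$, where $E_l=\{1\le|\eta_l|\le|\theta^0_l|+1\}$ if $s_l<N$, and $E_l=\{|\eta_l|\le|\theta_l^0|+1\}$ if $s_l=N$. For $\theta$ near $\theta^0$, every large $\xi$ equals $z(N)$ for some $N$, some pattern and some $\eta\in E$. Indeed, take $N-s_l$ to be the integer part of $\log^+|\xi_l|/\log|\theta_l|$. Then
\begin{equation}\label{eq:pattern}
|\xi|\le C\lambda_{\min}^{-N},\qquad|\widehat\mu(\xi)|\le\prod_{j=0}^{N-1}|\phi(x_j)|.
\end{equation}
For each non-empty $I\subset\{1,\dots,d\}$ choose a number $q_I>0$, and put
\begin{gather*}
L_I=\sum_{l\in I}\log|\theta^0_l|,\qquad P_I=\min\{P(q_I),2L_I\},\\
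F_k=\prod_{j=0}^{k-1}e^{P_{I(j)}}|\phi(x_j)|^{q_{I(j)}}.
\end{gather*}

\begin{lemma}\label{lma:upper}
For every $\eps>0$ there is a neighbourhood of $\theta^0$ in which almost every $\theta$ has the following property. For all large $N$, all patterns of length $N$ and all $k\le N$,
$$\int_EF_k\,d\eta\le e^{5\eps N},\qquad\sup_{\eta\in E}F_k\le\exp\Big(6\eps N+\sum_{j<k}L_{I(j)}\Big).$$
\end{lemma}

\begin{proof}
Choose positive Lipschitz functions $g_I\ge e^{P_I}|\phi|^{q_I}$ with $\int g_I\le e^\eps$ and $\max g_I\le e^{2L_I+\eps}$. Put $G_k=\prod_{j<k}g_{I(j)}(x_j)$, so that $G_k\ge F_k$. On $\R^I\times\R^I$ let $J_I$ act by $(a_l,b_l)\mapsto\theta^0_l(a_l+b_l,b_l)$, and let $\tau_I(a,b)=\tau(\sum_{l\in I}a_le_l)$. This pair is admissible, $|\det J_I|=e^{2L_I}$, and $J_I^j$ sends $(a_l,b_l)$ to $(\theta^0_l)^j(a_l+jb_l,b_l)$. By Proposition \ref{prop:key}, for all large $n$ and all $I$ and $y$,
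\begin{equation}\label{eq:block}
\int_{|a_l|,|b_l|\le1}\ \prod_{j<n}g_I(y_j+\tau_IJ_I^j(a,b))\,da\,db\le e^{2\eps n}.
\end{equation}
We choose $n$ large, then $\delta$ small, then $k_0$ large. Let $\Omega_k$ be the set of $(\eta,\theta)$ such that, for each $l$, the point $(\eta_l,\theta_l)$ is within distance $\delta(2+(1+(k-s_l)_+)^{-1})$ of $E_l\times\{\theta^0_l\}$ in the maximum norm. These sets decrease with $k$. We claim that
\begin{equation}\label{eq:step}
\int_{\Omega_{k+n}}G_{k+n}\le e^{3\eps n}\int_{\Omega_k}G_k
\end{equation}
whenever $k+n\le N$ and $I(j)$ equals a fixed set $I$ for $k-k_0\le j<k+n$.

Freeze the coordinates outside $I$. For $l\in I$ use $z=z_l(k)$ and $\theta_l$ as coordinates, and note that $|z|$ is exponentially large in $k-s_l\ge k_0$. Cut the $(z,\theta_l)$ plane into rectangles $[i,i+1)\times[i'/|i|,(i'+1)/|i|)$ with integers $i,i'$. Call a product of such rectangles over $l\in I$ a cell. In the variables $(\eta_l,\theta_l)$ these rectangles have diameter exponentially small in $k-s_l$. So a cell that meets $\Omega_{k+n}$ lies in $\Omega_k$.

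On a cell, $z\theta_l^j$ varies by $O(|j|\,|\theta_l|^j)$ for $-k\le j<0$. Thus $G_k$ varies by a bounded factor, and so does the Jacobian $|\theta_l|^{s_l-k}$ of the change of variables. These bounds do not depend on $n$. Write $z=z^*+a_l$ and $\theta_l=\theta^*(1+b_l/z^*)$, where $(z^*,\theta^*)=(i,i'/|i|)$. Then $(a_l,b_l)$ fills a rectangle in $[-1,1]^2$ whose area is bounded below, and for $0\le j<n$,
$$z\theta_l^j=z^*(\theta^*)^j+(\theta^0_l)^j(a_l+jb_l)+O_n(\delta+|z^*|^{-1}).$$
Absorb the first term and the frozen coordinates into $y$. By \eqref{eq:block}, the integral of $G_{k+n}$ over the cell is at most $Ce^{2\eps n}$ times that of $G_k$. This proves \eqref{eq:step}.

The condition for \eqref{eq:step} fails for only boundedly many multiples $k$ of $n$. Therefore $\int_{\Omega_k}G_k\le Ce^{3\eps k}$, uniformly in $N$, $s$ and $k$. There are at most $(N+1)^{d+1}$ pairs $(s,k)$. So by the Borel--Cantelli lemma, for almost every $\theta$ within $\delta$ of $\theta^0$ and all large $N$, the integral of $G_k$ over the $2\delta$-neighbourhood of $E$ is at most $e^{5\eps N}$. Finally, $G_k$ changes by a bounded factor when each $\eta_l$ moves by at most $\delta|\theta_l|^{-(k-s_l)_+}$. This gives the bound for the supremum.
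\end{proof}

\subsection{Frequencies with slow decay}\label{sec:lower}

In this subsection $\theta$ is generic, so that $(B,\tau)$ is admissible. Put $L=\log|\det B|$. Fix $q<q(L)$, write $K=K(q)<L$ and $a=P'(q)$, and let $0<\eps<(L-K)/5$. Choose a point $v_*$ and a small cube $Q$ centred at $0$ so that $v_*+3Q$ is disjoint from the coordinate hyperplanes and $|\widehat\mu|\ge1/2$ on $A(v_*+3Q)$.

\begin{prop}\label{prop:lower}
There is $C$, independent of $\eps$, and there is an integer $n$ such that for all large multiples $N$ of $n$,
$$\big|\{v\in v_*+3Q:|\widehat\mu(B^{N-1}v)|\ge e^{-(a+C\eps)N}\}\big|\ge e^{-(K+4\eps)N}.$$
\end{prop}

For $x\in(\T^r)^n$ put $\Sigma(x)=\sum_{j<n}\log|\phi(x_j)|$, which lies in $[-\infty,0]$. Write $\ell v=(\tau B^jv)_{0\le j<n}$ and $Q_n=e^{-\sqrt n}Q$.

\begin{lemma}\label{lma:windows}
There are $c>0$ and arbitrarily large $n$ with the following properties, where $C_0$ does not depend on $\eps$ or $n$.
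\begin{itemize}
\item[(i)] For every $y\in(\T^r)^n$, we have $\Sigma(y+\ell v)\ge-C_0n$ on at least half of $Q_n$.
\item[(ii)] For all $y$ outside a set of measure $e^{-cn}$, we have $\Sigma(y+\ell v)\ge-(a+2\eps)n$ on a proportion at least $e^{-(K+2\eps)n}$ of $Q_n$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The $b_j$ are distinct, so by compactness $\sup_{v\in Q}|\phi(y_j+\tau v)|$ is bounded below. The box $B^jQ_n$ contains $tQ$, where $t=\min\{1,e^{-\sqrt n}\min_l|\theta_l|^j\}$. Two applications of Lemma \ref{lma:remez}(i) give
$$\avg_{v\in Q_n}\log|\phi(y_j+\tau B^jv)|\ge-C(1+\log t^{-1}).$$
Summing over $j<n$ gives at least $-Cn$. Now apply Markov's inequality to $-\Sigma$.

(ii) Take the $n_0$-fold product of the density $e^{P(q)}|\phi|^q$, truncate it at height $e^{(K+\eps/2)n_0}$, add a small constant and normalise. For large $n_0$, the law of large numbers shows that this gives a positive continuous probability density $\gamma\le e^{(K+\eps)n_0}$ on $(\T^r)^{n_0}$, under which the mean of $\sum_{j<n_0}\log|\phi(x_j)|$ is at least $-(a+\eps)n_0$. Let $n$ be a multiple of $n_0$ and let $G$ be the product of $n/n_0$ copies of $\gamma$. Since $|\phi|^{-t}$ is integrable for small $t$, Chernoff's bound gives $c_1>0$ such that the set $\Xi=\{\Sigma<-(a+2\eps)n\}$ satisfies $\int_\Xi G\le e^{-c_1n}$.

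The function $Z(y)=\avg_{v\in Q_n}G(y+\ell v)$ has mean $1$. As $K+\eps<L$, Proposition \ref{prop:key} and Remark \ref{rem:blocks} give $\max Z\le e^{o(n)}$. Hence $Z\ge1/2$ on a set of measure $e^{-o(n)}$. Changing one block of $y$ changes $\log Z$ by at most $\log(\max\gamma/\min\gamma)$. By McDiarmid's inequality \cite{McD}, for each $t>0$ the set where $\log Z$ differs from its mean by more than $tn$ has exponentially small measure. So this mean is at least $-o(n)$, and $Z\ge e^{-tn}$ outside a set of exponentially small measure.

Take $t<\min\{\eps,c_1/2\}$. By Markov's inequality, $\avg_{v\in Q_n}(G1_\Xi)(y+\ell v)\le e^{-c_1n/2}$ outside a set of measure $e^{-c_1n/2}$. For the remaining $y$, the complement of $\Xi$ contributes at least $e^{-tn}/2$ to $Z(y)$. Since $G\le e^{(K+\eps)n}$, this proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Take $n$ large as in Lemma \ref{lma:windows}. We may assume $C_0>a+3\eps$. Let $h_1$ and $e^{(K+3\eps)n}h_2$ be continuous functions from $(\T^r)^n$ to $[0,1]$ with the following properties. The first equals $1$ where $\Sigma\ge-(a+2\eps)n$ and vanishes where $\Sigma\le-(a+3\eps)n$. The second equals $1$ where $\Sigma\ge-C_0n$ and vanishes where $\Sigma\le-2C_0n$. Put
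\begin{gather*}
Z_i(y)=\avg_{v\in Q_n}h_i(y+\ell v),\qquad Z=Z_1+Z_2,\\
\rho_i(x)=h_i(x)\avg_{v\in Q_n}Z(x-\ell v)^{-1}.
\end{gather*}
Then $\int\rho_i=\int Z_i/Z$. By Lemma \ref{lma:windows},
$$\rho_i\le2e^{(K+3\eps)n},\qquad\int\rho_1\le1,\qquad\int\rho_2\le e^{-cn}+e^{-\eps n}.$$
With $c'=\min\{c,\eps\}$, the function $\rho=\rho_1+e^{c'n}\rho_2$ therefore satisfies $\int\rho\le3$ and $\max\rho\le e^{Ln}$.

\textbf{Step 1}: A random frequency. Let $N=mn$, and write $x^k(v)=\ell(B^{kn}v)$ for the $k$-th block of the orbit of $v$. Start from $v_0=v_*$. Given $v_k$, choose $w_k$ uniformly in $Q$. Then choose a \textit{type} $i_k\in\{1,2\}$ and a point $w_k'\in Q_n$, with joint density proportional to $h_{i_k}(x^k(v_k)+\ell w_k+\ell w'_k)$. Put $u_k=w_k+w_k'$ and $v_{k+1}=v_k+B^{-kn}u_k$. After stage $m-1$, choose $u_m=w_m$ uniformly in $Q$ and put $v=v_m+B^{-mn}u_m$.

For $k<m$, the conditional density of $(i_k,u_k)$ given the past is at most $\rho_{i_k}(x^k(v_{k+1}))/|Q|$. Write $v=v_{k+1}+B^{-(k+1)n}t_k$. Then $t_k\in3Q$ and $v\in v_*+3Q$. The map $(u_0,\dots,u_m)\mapsto(v,t_0,\dots,t_{m-1})$ is triangular with Jacobian $1$. This has two consequences, with constants $C$ independent of $n$. First,
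\begin{equation}\label{eq:density}
\text{the density of $v$ is at most }C^me^{(K+3\eps)N}.
\end{equation}
Secondly, let $M$ be the number of stages of type $2$, and put $\tilde\rho(x)=\avg_{t\in3Q}\rho(x-\ell B^{-n}t)$. Then
$$\E e^{c'nM}\le C^m\int_{v_*+3Q}\prod_{k<m}\tilde\rho(x^k(v))\,dv\le(4C)^m$$
for large $m$, by Proposition \ref{prop:key} and Remark \ref{rem:blocks}. If $n$ is large, it follows that $\P(M\ge\eps m)\le2^{-m-1}$.

\textbf{Step 2}: Avoiding the zeros of $\phi$. By construction, $\Sigma(x^k(v_{k+1}))$ is at least $-(a+3\eps)n$ for type $1$, and at least $-2C_0n$ in any case. We must control the change from $v_{k+1}$ to $v$. For $1\le i\le n$ put
$$\psi_i(w)=\phi(\tau B^{(k+1)n-i}v_{k+1}+\tau A^iw).$$
The factors of the $k$-th block are $\psi_i(0)$ at $v_{k+1}$ and $\psi_i(t_k)$ at $v$. Moreover $t_k=w_{k+1}+O(e^{-\sqrt n})$.

Let $\lambda$ be the spectral radius of $A$. Call $i$ \textit{critical} if $i\le\sqrt n$ or $|\psi_i(0)|\le\lambda^{i/2}$. Since $\sum_i\log|\psi_i(0)|\ge-2C_0n$, there are $O(\sqrt n)$ critical indices. For the others $|\psi_i(t_k)/\psi_i(0)|\ge1-C\lambda^{i/2}$, so together they lose $O(1)$ in $\Sigma$.

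Call block $k$ \textit{safe} if $|\psi_i(w_{k+1})|\ge n^{-|\cA|}\sup_Q|\psi_i|$ for every critical $i$. By Lemma \ref{lma:remez}(i), this has conditional probability at least $1-O(n^{-1/2})\ge1/2$ given the stages up to $k$. In that case Lemma \ref{lma:remez}(ii) gives $|\psi_i(t_k)|\ge\frac12n^{-|\cA|}|\psi_i(0)|$ for every critical $i$. Hence a safe block satisfies
$$\Sigma(x^k(v))\ge\Sigma(x^k(v_{k+1}))-O(\sqrt n\log n).$$

With probability at least $2^{-m}-2^{-m-1}$, all blocks are safe and $M<\eps m$. On this event $\sum_{k<m}\Sigma(x^k(v))\ge-(a+4\eps+2C_0\eps)N$. The proposition follows from \eqref{eq:product} and \eqref{eq:density}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

For $v\in v_*+3Q$, the norm $|B^{N-1}v|$ is comparable to $\lambda_{\min}^{-N}$. So Proposition \ref{prop:lower} gives $\alpha(\mu)\le P'(q)/\log\lambda_{\min}^{-1}$ for every generic $\theta$ and every $q<q(L)$. Letting $q\to q(L)$, we obtain the inequality $\le$ in \eqref{eq:main}.

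For the converse let $\theta^0$ be generic with all $|\theta_l^0|>\varrho_0^{-1}$. Apply Lemma \ref{lma:upper} with $q_I=q(L_I)$. By the definition of $\varrho_0$ we have $P_I=P(q_I)=L_I+q_I\Lambda(L_I)$. The bound for the supremum therefore says that
$$\sum_{j<k}q_{I(j)}\big(\log|\phi(x_j)|+\Lambda(L_{I(j)})\big)\le6\eps N\qquad\text{for all }k\le N.$$
The sets $I(j)$ increase with $j$, and hence so do the numbers $q_{I(j)}$. Summation by parts gives
$$\sum_{j<N}\log|\phi(x_j)|\le-\sum_{j<N}\Lambda(L_{I(j)})+C\eps N\le-\big(\Lambda(L_{\{1,\dots,d\}})-C\eps\big)N,$$
because $\Lambda$ is decreasing. Here $C=6/\min_Iq_I$ is locally bounded in $\theta^0$. By \eqref{eq:pattern} and continuity, the inequality $\ge$ in \eqref{eq:main} holds up to an error $O(\eps)$ for almost every $\theta$ in a neighbourhood of $\theta^0$. For each $\eps$, countably many such neighbourhoods cover the generic parameters in question. Letting $\eps\to0$ along a sequence completes the proof. Corollary \ref{cor:bernoulli} follows by Lemma \ref{lma:P}. \qed

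\subsection{Proof of Theorem \ref{thm:Lq}}

When $d=1$ there is only one pattern of each length. By Lemma \ref{lma:upper} and the same covering argument, for each $q$ and almost every $\lambda$ both
$$\int_{\theta^N\le|\xi|\le\theta^{N+1}}|\widehat\mu(\xi)|^q\,d\xi\qquad\text{and}\qquad\sup_{\theta^N\le|\xi|\le\theta^{N+1}}|\widehat\mu(\xi)|^q$$
are at most $\exp(N(L-\min\{P(q),2L\})+o(N))$. This gives (i) for rational $q$, and then for all $q$ by monotonicity and continuity.

Let $q'<q(L)$. By Proposition \ref{prop:lower}, for infinitely many $N$ the integral of $|\widehat\mu|^q$ over $B^{N-1}(v_*+3Q)$ is at least $\exp(N(L-K(q')-qP'(q')-O(\eps)))$. So $s_q(\mu)\le(K(q')+qP'(q'))/L$. Letting $q'$ increase to $\min\{q,q(L)\}$ gives (ii).

Now let $\lambda<\varrho_0$. For $q\le q(L)$ we have $P(q)\le2L$, so (i) gives equality. For $q>q(L)$, Theorem \ref{thm:main} gives
$$s_q(\mu)\ge s_{q(L)}(\mu)+(q-q(L))\Lambda(L)/L=1+q\Lambda(L)/L.\qed$$

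\section{Proof of the large deviation theorem}\label{sec:proofkey}

Throughout this section $(J,\tau)$ is admissible. We write $h$ for differential entropy, $H(\cdot)$ for Shannon entropy and $I(\,\cdot\,;\cdot\,)$ for mutual information. For a random variable $Z$ in a torus, $\KL(Z)=-h(Z)$ is its relative entropy with respect to Haar measure. We use without comment the chain rule, the data processing inequality, and the continuity of mutual information along increasing $\sigma$-algebras, see \cite{Gr}.

\subsection{Stationary processes}

Let $\kappa$ be a strictly positive trigonometric polynomial on $\T^r$ with integral $1$. A \textit{smoothed process} is a sum $X=X'+\zeta$, where $X'=(X'_j)_{j\in\Z}$ is a stationary process in $\T^r$, and the $\zeta_j$ are independent of each other and of $X'$, with density $\kappa$. If $X'$ is ergodic, then so is $X$.

Write $X_F$ for the restriction of $X$ to $F\subset\Z$, and put $\cK_n=\KL(X_{[0,n)})\le Cn$. By stationarity the increments $\cK_{n+1}-\cK_n$ increase to a limit $\cK=\cK(X)\ge\cK_1$, and
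\begin{equation}\label{eq:excess}
I(X_{<0};X_{[0,n)})=n\cK-\cK_n=o(n).
\end{equation}

For $v\in V$ now put $\ell v=(\tau J^jv)_{j\in\Z}$. Let $W\subset V$ be a $J$-invariant subspace. Let $G_a$, $a\in\Z$, be standard Gaussian vectors in $W$, independent of each other and of $(X',\zeta)$. Define
$$U_a=\sum_{b\ge a}J^{-b}G_b,\qquad Y^a=X+\ell U_a.$$
We think of $G_a$ as the $a$-th digit of $U_0$. Let $S$ be the shift acting on both $X$ and $G$. Then $U_0\circ S=JU_1$ and $Y^0_j\circ S=Y^1_{j+1}$. Conditioning on the first $a$ digits turns $Y^0$ into $Y^a$. Put
$$D_W(X)=I(G_0;Y^0)\le I(G_0;U_0)=\log|\det J|_W|,$$
and write $D(X)=D_V(X)$. The relative entropy between $\kappa$ and its translate by $t$ is at most $C|t|$. Consequently
\begin{equation}\label{eq:fine}
I(U_n;(\ell U_n+\zeta)_{[0,n)})\le C\sum_{j<n}\E|J^jU_n|\le C.
\end{equation}

\begin{lemma}\label{lma:rate}
We have $D_W=\lim_n\frac1nI(U_0;Y^0_{[0,n)})=\cK-\lim_n\frac1n\KL(Y^0_{[0,n)})$. Moreover $D\ge D_W$.
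\end{lemma}

\begin{proof}
By the chain rule and stationarity,
$$I(U_0;Y^0_{[0,n)})=\sum_{a=0}^{n-1}I(G_0;Y^0_{[-a,n-a)})+I(U_n;Y^n_{[0,n)}).$$
The last term is bounded by \eqref{eq:fine}. The other terms are at most $D_W$, and tend to $D_W$ as $a$ and $n-a$ tend to infinity. This gives the first formula. The second follows from $I(U_0;Y^0_{[0,n)})=\cK_n-\KL(Y^0_{[0,n)})$. Passing from $W$ to $V$ adds an independent term to $Y^0$, which can only decrease $\KL$.
\end{proof}

The heart of the proof is the following inequality.

\begin{prop}\label{prop:dichotomy}
If $X$ is an ergodic smoothed process, then
$$D(X)\ge\min\{\cK(X),\log|\det J|\}.$$
\end{prop}

Call $W$ \textit{decodable} if $U_0$ is almost surely a function of $Y^0$. If $V$ is decodable, then $D=\log|\det J|$ and there is nothing to prove. Otherwise we fix a non-decodable invariant subspace $W$ of least dimension. We will show that $D_W=\cK$.

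\subsection{The conditional law of the digits}

Let $\eta$ be the conditional law of $U_0$ given $Y^0$.

\begin{lemma}\label{lma:span}
Almost surely, the support of $\eta$ affinely spans $W$.
\end{lemma}

\begin{proof}
Let $\cS^a\subset W$ be the direction space of the affine hull of the conditional law of $U_a$ given $Y^a$. The law of $U_0$ given $(Y^0,G_0)$ is a translate of the law of $U_1$ given $Y^1$. Almost surely it is carried by the affine hull of $\eta$, so $\cS^1\subset\cS^0$. On the other hand $\cS^0\circ S=J\cS^1$, so the dimensions of $\cS^0$ and $\cS^1$ have the same law. Hence $\cS^0=\cS^1$, and $\cS^0\circ S=J\cS^0$.

Thus the law of $\cS^0$ is a $J$-invariant probability measure on the union of the Grassmannians of $W$. The eigenvalues of $J^2$ and of its exterior powers are positive, so every $J^2$-orbit in a Grassmannian converges. It follows that $\cS^0$ is almost surely fixed by $J^2$. By admissibility $J$ is a polynomial in $J^2$, so $\cS^0$ is fixed by $J$. Therefore $\cS^0$ is $S$-invariant, and by ergodicity it equals a constant invariant subspace $W'$.

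Suppose that $W'\ne W$. Then $W'$ is decodable. Write $U_0=U^\perp+U^\parallel$, with $U^\parallel\in W'$ and $U^\perp$ orthogonal to $W'$. By the definition of $W'$, the component $U^\perp$ is a function of $Y^0$. The component $U^\parallel$ is a non-degenerate Gaussian vector in $W'$, independent of $X$. All such vectors have equivalent laws, so the decodability of $W'$ shows that $U^\parallel$ is a function of $X+\ell U^\parallel=Y^0-\ell U^\perp$. Then $W$ is decodable, a contradiction.
\end{proof}

\subsection{Almost periods}

For $a\ge0$ put
$$\Phi_n(a)=\KL(Y^{-a}_{[0,n)})=\KL(Y^0_{[a,a+n)}).$$
This decreases with $a$. By Lemma \ref{lma:rate}, our aim is to prove that $\Phi_n(0)=o(n)$. Exponential separation is used only in the next lemma.

\begin{lemma}\label{lma:far}
There is an integer $C_1$ such that $\Phi_n(C_1n)\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
The density of $Y^{-a}_{[0,n)}$ is a trigonometric polynomial with frequencies $k=(k_j)_{j<n}$, where each $k_j$ lies in the spectrum of $\kappa$. Let $v\in W$ be a unit eigenvector with eigenvalue $\vartheta$. Since $U_{-a}$ is the sum of $J^aG_{-a}$ and an independent term, the Fourier coefficient at $k$ has modulus at most
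$$\exp\Big(-2\pi^2|\vartheta|^{2a}\Big|\sum_{j<n}(k_j\cdot\tau v)\vartheta^j\Big|^2\Big).$$
For $a=C_1n$ with $C_1$ large, this is at most $\exp(-e^n)$ whenever $k\ne0$. There are at most $e^{Cn}$ frequencies, so the density tends uniformly to $1$.
\end{proof}

Call a non-negative quantity depending on $(a,n)$ \textit{negligible} if its average over $0\le a<C_1n$ tends to zero as $n\to\infty$. Let $F=[a,a+n)$, and let $\cF_a$ be the $\sigma$-algebra generated by $Y^0_{<a}$. Let $(U'_b)$ be an independent copy of $(U_b)$, and let $\sigma$ be the conditional law of $(X+\ell U_0')_F$ given $\cF_a$. Write $T_v$ for translation by $(\ell v)_F$, and put
$$\omega(v)=\|T_v\sigma-\sigma\|_{\mathrm{TV}},\qquad v\in W.$$
The random function $\omega$ is even and subadditive. It satisfies $\omega(v)\le C|v|$, because $U_0'$ is Gaussian.

\begin{lemma}\label{lma:periods}
If $U^{(0)}$ and $U^{(1)}$ are conditionally independent samples from the law of $U_0$ given $\cF_a$, then $\E\,\omega(U^{(1)}-U^{(0)})$ is negligible.
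\end{lemma}

\begin{proof}
Fix $R\ge1$ and write $\Gamma=(G_0,\dots,G_{R-1})$. Since $I(\Gamma;Y^0)$ is finite,
$$I(\Gamma;Y^0_F\mid\cF_a)\le I(\Gamma;Y^0)-I(\Gamma;Y^0_{<a})\to0\qquad(a\to\infty).$$
So the left side is negligible. Next, by stationarity,
$$I(\Gamma;X_F\mid\cF_a)=I(G_{[-a,-a+R)};X_{[0,n)}\mid Y^{-a}_{<0}).$$
Sum this over a finite arithmetic progression of values of $a$ with difference $R$ and largest term $a_1$. By the chain rule, the sum is the mutual information between a string of consecutive digits and $X_{[0,n)}$, given $Y^{-a_1}_{<0}$. It is therefore at most $I((G,X_{<0});X_{[0,n)})$, which is $o(n)$ by \eqref{eq:excess}. Hence $I(\Gamma;X_F\mid\cF_a)$ is negligible too.

By Pinsker's inequality, conditioning on $\Gamma$ in addition to $\cF_a$ changes the laws of $X_F$ and of $Y^0_F$ by a negligible amount in expected total variation. Now
$$(Y^0+\ell U_0')_F=\big(X+\ell U'_0+\ell(U_0-U_R)+\ell U_R\big)_F,$$
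and $U_0-U_R$ is a function of $\Gamma$. Because of the Gaussian term $U_0'$, deleting $\ell U_R$ changes the conditional law given $(\cF_a,\Gamma)$ by at most $C\,\E|U_R|$ on average. Let $\sigma'$ be the law of the left side given $\cF_a$. We conclude that $\E\|T_{U_0-U_R}\sigma-\sigma'\|_{\mathrm{TV}}$ is at most $C\,\E|U_R|$ plus a negligible term. The same then holds for $\E\|T_{U_0}\sigma-\sigma'\|_{\mathrm{TV}}$. As $R$ is arbitrary, this last quantity is negligible. Both $\sigma$ and $\sigma'$ are $\cF_a$-measurable, so the lemma follows from the triangle inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dichotomy}]
Fix $\eps>0$. As $a\to\infty$, the law of $U_0$ given $\cF_a$ converges weakly to $\eta$ almost surely. Take conditionally independent samples $U^{(0)},\dots,U^{(m)}$ from this law. By Lemma \ref{lma:span}, we can choose $m$ and $M$ so that the following event has probability at least $1-\eps$ for all large $a$: some of the differences $v_i=U^{(i)}-U^{(0)}$ form a basis of $W$, with lengths less than $M$ and determinant greater than $1/M$ in modulus. Let $\Theta$ denote $\cF_a$ together with the samples.

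Fix $R\ge1$ and put $\xi=U'_{-R}-U'_0$. This vector is independent of $(\Theta,X,U_0')$. With $Z=(X+\ell U_0'+\ell\xi)_F$ we have
$$\Phi_n(a)-\Phi_n(a+R)=I(\xi;Z)\le I(\xi;Z\mid\Theta).$$
On the event above, reduce $\xi$ modulo the lattice spanned by the basis. This gives a vector $w$ with $|w|\le C_M$ and, by subadditivity,
$$\omega(\xi-w)\le C_M(1+|\xi|)\max_i\omega(v_i).$$
Off the event put $w=0$. Let $Z'=(X+\ell U_0'+\ell w)_F$. Given $(\xi,\Theta)$, the laws of $Z$ and $Z'$ are $T_\xi\sigma$ and $T_w\sigma$. Couple them optimally, and let $\Xi$ be the event that they differ. By Lemma \ref{lma:periods}, $\P(\Xi)$ is at most $\eps$ plus a negligible term.

Let $\bar\xi$ be the point nearest to $\xi$ in a fixed lattice of $W$. Then
\begin{align*}
I(\xi;Z\mid\Theta)&=I(\xi;Z\mid\bar\xi,\Theta)+I(\bar\xi;Z\mid\Theta)\\
&\le I(\xi;\xi+U_0'\mid\bar\xi)+I(\bar\xi;Z'\mid\Theta)+\log2+\P(\Xi)H(\bar\xi\mid\Xi).
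\end{align*}
The first term is bounded, since $\xi-\bar\xi$ is bounded. The second is at most $I(w;w+U_0'\mid\Theta)\le C'_M$. For the last, $\E|\xi|\le e^{CR}$ gives $H(\bar\xi\mid\Xi)\le CR+C\log\P(\Xi)^{-1}$. Altogether
$$\Phi_n(a)-\Phi_n(a+R)\le C_M''+CR\,\P(\Xi),$$
where $C$ does not depend on $\eps$ or $R$, and $C''_M$ does not depend on $R$.

Sum this over $0\le a<C_1n$. The left side telescopes to at least $R(\Phi_n(R)-\Phi_n(C_1n))$. Also $\Phi_n(0)-\Phi_n(R)\le I(\xi;\xi+U_0')$, which does not depend on $n$. By Lemma \ref{lma:far},
$$\limsup_{n\to\infty}\Phi_n(0)/n\le C_1(C_M''/R+C\eps).$$
Let $R\to\infty$ and then $\eps\to0$. Lemma \ref{lma:rate} now gives $D\ge D_W=\cK$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

By adding a small constant, we may assume that $g>0$. Choose a sequence $N\to\infty$ and points $y=y^{(N)}$ for which the integrals $Z_N$ in the proposition satisfy $\frac1N\log Z_N\to p$, where $e^p$ is the upper limit to be bounded. Let $U$ be the random point of $Q$ with density $Z_N^{-1}\prod_{j<N}g(x_j)$, where $x=y+\ell U$ and $y$ is extended by zero. Then
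\begin{equation}\label{eq:gibbs}
h(U)=\log Z_N-\sum_{j<N}\E\log g(x_j).
\end{equation}
Let $X^{(N)}$ be the sequence $x$ shifted by an independent uniform time $k\in[0,N)$. After passing to a subsequence, $X^{(N)}$ converges in law to a stationary process $X'$. Fix $\eps>0$, and choose $\kappa$ so concentrated near $0$ that $X=X'+\zeta$ satisfies $\E\log g(X_0)\ge\E\log g(X'_0)-\eps$. From now on the digits take values in all of $V$.

\textbf{Step 1}: We show that
\begin{equation}\label{eq:variational}
D(X)\le\E\log g(X_0')-p.
\end{equation}
Let $(U_b)$, $(U'_b)$ and $(U''_b)$ be independent copies of the Gaussian sums, independent of $U$ and $\zeta$. Put $S_k=U+U''_k$ and $h_k=h(S_k)$. The numbers $h_k$ decrease with $k$, and $h(U)\le h_k\le h_0\le C$. Given $S_k$, the block $x_{[k,k+n)}$ is a translate of $(\ell\Delta)_{[0,n)}$, where $\Delta=-J^kU''_k$ has the law of $U_0$. Hence
\begin{align*}
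I\big(U_0;x_{[k,k+n)}+(\zeta+\ell U_0)_{[0,n)}\big)&\le I\big(U_0;(\ell(\Delta+U_0)+\zeta)_{[0,n)}\mid S_k\big)\\
&\le I(U_0;\Delta+U_0+U'_n\mid S_k)+C\\
&\le C-h(\Delta+U'_n\mid S_k).
\end{align*}
In the second line we inserted $U'_n$ at a bounded cost, by \eqref{eq:fine}. In the third we used that $\Delta+U_0+U'_n$ has bounded variance. The vector $\tilde U=U+J^{-k}U'_n$ has the law of $S_{k+n}$. Also
$$I(\tilde U;S_k)\le I(U;S_k)=h_k-h(U_0)+k\log|\det J|.$$
Since $\Delta+U_n'=J^k(\tilde U-S_k)$, we obtain
$$h(\Delta+U'_n\mid S_k)=k\log|\det J|+h_{k+n}-I(\tilde U;S_k)\ge h_{k+n}-h_k+h(U_0).$$
Revealing the random time $k$ can only increase the mutual information with $U_0$. So averaging over $k$ gives
$$I\big(U_0;(X^{(N)}+\zeta+\ell U_0)_{[0,n)}\big)\le C+\frac nN\,(h_0-h(U)).$$
For fixed $n$ the left side converges to $I(U_0;Y^0_{[0,n)})$, because the smoothed densities converge uniformly. Let $N\to\infty$, using \eqref{eq:gibbs}. Then divide by $n$ and apply Lemma \ref{lma:rate}. This proves \eqref{eq:variational}.

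\textbf{Step 2}: Ergodic decomposition. The ergodic components of $X$ are smoothed processes $X^\iota$, obtained from those of $X'$. Since $Y^0_j-X_j\to0$ as $j\to-\infty$, the ergodic theorem shows that the component $\iota$ is a function of $Y^0$. It is independent of the digits. Thus $D(X)=I(G_0;Y^0\mid\iota)$ is the average of the numbers $D(X^\iota)$. For each component, Jensen's inequality gives
$$\cK(X^\iota)\ge\KL(X^\iota_0)\ge\E\log g(X^\iota_0)-\log\int g.$$
So Proposition \ref{prop:dichotomy} yields
$$\E\log g(X^\iota_0)-D(X^\iota)\le\max\Big\{\log\int g,\ \log\frac{\max g}{|\det J|}\Big\}.$$
Averaging over $\iota$ and using \eqref{eq:variational}, we see that $p-\eps$ is at most the right side. As $\eps$ is arbitrary, the proof is complete. \qed

\end{document}
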